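# A linear-time canonical form for graphs of bounded treewidth

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that for every $k$, graphs of treewidth at most $k$ can be put in canonical form, and hence tested for isomorphism, in deterministic linear time. This settles the dependence on the number of vertices. To our knowledge, no subquadratic bound was known for general $k$.

We alternate between splitting a graph into connected pieces, which is canonical, and cutting a piece along a few vertices, which involves a choice. The hard choice is the first one. We show that its candidates can be halved invariantly until either few of them remain or the graph turns out to be a ring. On rings, the problem becomes one about circular words.

## 1 Introduction

Graphs of bounded treewidth are a standard setting for linear-time algorithms. Their tree decompositions can be found in linear time [6], and every monadic second-order property can then be decided within the same bound [2, 9]. Isomorphism escapes this scheme, because two copies of a graph may come with unrelated decompositions.

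Bodlaender gave a polynomial isomorphism test for each bound $k$ on the treewidth, with an exponent growing with $k$ [5]. Lokshtanov, Pilipczuk, Pilipczuk and Saurabh made the exponent independent of $k$: they compute canonical forms in time $2^{O(k^5\log k)}n^5$ [20]. Later work reduced the dependence on $k$ [16] and the space [13].

There remains the question of whether linear time suffices, as it does for trees [1] and planar graphs [18]. For $k\le 3$, Arnborg and Proskurowski obtained canonical forms in linear or nearly linear time, depending on the space allowed [3]. They use reduction rules specific to these values. We answer the question for all $k$. We construct a function $\mathrm{can}$, computable in time $f(k)\cdot n$ with $f$ computable, such that for all graphs $G,H$ of treewidth at most $k$,

$$\mathrm{can}(G)=\mathrm{can}(H)\quad\text{if and only if}\quad G\simeq H .$$

Doumane, Humeau and Pous [12] axiomatise isomorphism at treewidth three and do not study its complexity. They observe that a graph with designated sources splits uniquely into *full prime* components. All ambiguity therefore lies in choosing the next vertices to turn into sources. They identify *anchors*, on which all decompositions can be made to agree, and they analyse separately the *hard* graphs, which have none. We borrow some of their terminology, and our algorithm has a similar shape. Our anchors are small sets of vertices, and our analogues of hard graphs are rings.

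Consider a cycle with coloured vertices. Once two consecutive vertices are fixed, it can be read in a unique way. Trying all starting points takes quadratic time, and doing better amounts to finding the least rotation of a circular word [7]. Now let the vertices be replaced by gadgets, with large graphs attached to them. The circular word is then hidden. Moreover, a circular ladder and a Möbius ladder look alike around every vertex, so local information alone cannot be enough.

The argument has two parts. In the first, we reduce to graphs called *atoms*, where two non-adjacent vertices determine a tree decomposition of bounded width. This follows [20]. What we add is a way of computing each bag in constant time.

The second part selects a bounded number of starting vertices (Lemma 4.4). We maintain an invariant set $X$ of candidates. We enlarge it by a constant factor, so that the rest of the graph falls into pieces with few neighbours, and we examine the graph induced on the enlarged set through these pieces. Its vertices of high degree, or with a rare neighbourhood, form an invariant set of size at most $|X|/2$. If there are none, we prove that it is a ring (Proposition 7.2). This step is inspired by the theorem of DeVos and Mohar on vertex-transitive graphs with small separations [11], but it only assumes local homogeneity. Shrinking a graph until it is homogeneous is also the strategy of [18].

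The proofs of three auxiliary propositions are given in the appendix.

## 2 Graphs, canonical forms

Graphs are finite and simple, and $n$ is the number of vertices. For a set $C$ of vertices, $N(C)$ is the set of its neighbours outside $C$, $N[C]=C\cup N(C)$, and $\partial C$ is the set of edges with exactly one end in $C$. A *separator* is a set whose removal leaves at least two components. Cliques may be empty.

A *separation* is a pair $(A,B)$ of sets covering the vertices, with no edge between $A\setminus B$ and $B\setminus A$. Its *order* is $|A,B|=|A\cap B|$. For any two separations,

$$|A\cap A',B\cup B'|+|A\cup A',B\cap B'|=|A,B|+|A',B'|.\tag{1}$$

Hence among the separations of minimum order with $L\subseteq A$ and $L'\subseteq B$, there is a *leftmost* one, with $A$ smallest and $B$ largest. Similarly, non-adjacent vertices $u,v$ have a unique minimum separator closest to $u$.

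The *adhesion sets* of a tree decomposition are the intersections of adjacent bags. The *torso* at a node is the graph induced by its bag, with each incident adhesion set made into a clique.

**Convention 2.1.** We fix $k\ge1$. *Bounded* means bounded by a computable function of $k$, and $O(\cdot)$ hides such functions. Algorithms run on a RAM with words of logarithmic length.

We use the following standard facts about a graph $G$ of treewidth at most $k$.

- **(T1)** A tree decomposition of width at most $k$ can be computed in linear time [6]. So can an ordering in which each vertex has at most $k$ later neighbours. Thus $G$ has at most $kn$ edges and $O(n)$ cliques, and data attached to a clique can be accessed in constant time.
- **(T2)** For every set $S$, some separation $(A,B)$ of order at most $k+1$ satisfies $|S\setminus A|,|S\setminus B|\le\frac23|S|$.
- **(T3)** Every non-empty set $X$ lies in a set $K_0$ of size at most $2(k+1)|X|$ such that each component of $G-K_0$ has at most $2k+2$ neighbours. (Take one bag for each vertex of $X$, and close under least common ancestors.)

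**Definition 2.2.** A *coloured graph* is a graph in which every ordered clique carries a positive integer in $O(n)$. Isomorphisms preserve these colours. To *canonise* a class of coloured graphs is to number the vertices of each member by $1,\dots,n$, so that isomorphic inputs yield the same numbered coloured graph.

The *code* of a numbered coloured graph is the sorted list of its ordered cliques and their colours. Radix sort produces it in linear time. A construction is *invariant* if every isomorphism between inputs maps output to output.

**Definition 2.3.** A *piece* is a non-empty connected set $C$ of vertices. Its *sources* are the vertices of $N(C)$.

Pieces correspond to the full prime graphs of [12]. For $Z\subseteq C$, the set $C\setminus Z$ splits into pieces in a unique way, so only $Z$ has to be chosen.

## 3 Queries and gluing

We need two tools. The first evaluates monadic second-order (MSO) queries with parameters, in a time which hardly depends on the size of the graph. It builds on [14]; see [19] for related results.

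**Proposition 3.1.** *Fix an MSO formula $\varphi(X_1,\dots,X_r;y_1,\dots,y_q)$ on graphs, which may use an auxiliary linear order on the vertices. A graph of treewidth at most $k$ can be preprocessed in linear time, fixing this order, so that the following holds. Given sets $X_i$ of total size $x$, the $z$ tuples satisfying $\varphi$ can be listed in time $O(x+z+\sqrt n)$. If $q=1$ and $x$ is bounded, they can be listed in time $O(1+z)$.*

The second extends the tree isomorphism algorithm of [1].

**Proposition 3.2.** *Let $\mathcal C$ be a class of graphs of bounded treewidth whose colourings can be canonised in linear time. Consider a list of coloured graphs of bounded treewidth and total size $n$. Assume that they come with rooted tree decompositions of total size $O(n)$, with bounded adhesion sets and torsos in $\mathcal C$.*

*In time $O(n)$, one can number each member and give it a rank in $O(n)$. Two members have equal ranks exactly when they are isomorphic, decompositions included. In isomorphic lists, corresponding members get the same rank and the same code.*

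This applies in particular when bags are bounded, since torsos can then be canonised by brute force.

## 4 Outline of the algorithm

**Definition 4.1.** A graph is *saturated* if it has treewidth at most $k$ and any two non-adjacent vertices are separated by at most $k$ other vertices. An *atom* is a saturated graph in which no clique is a separator.

The following reduction is that of [13, 20], carried out in linear time.

**Proposition 4.2.** *If coloured atoms can be canonised in linear time, then so can all coloured graphs of treewidth at most $k$.*

In an atom, a piece $C$ whose sources form a clique must satisfy $N[C]=V(G)$. All other pieces can be decomposed without making any choice.

**Lemma 4.3 (Decomposing pieces).** *Let $G$ be an atom, and let $K$ be a set such that for every component $C$ of $G-K$, the set $N(C)$ is bounded and is not a clique. In total time $O(n)$, one can compute for each such $C$ a rooted tree decomposition of $G[N[C]]$ of bounded width, whose root bag contains $N(C)$. The construction is invariant.*

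We prove this in Section 5. To use it, we need somewhere to start. An invariant bounded set of vertices need not exist, as cycles show. We therefore only ask for invariance up to automorphisms.

**Lemma 4.4 (Selecting candidates).** *Let $G$ be a coloured atom and $S$ an ordered clique which does not cover $G$. In time $O(n)$, one can compute a non-empty bounded set $Y\subseteq V(G)\setminus S$ such that the set of isomorphism types of $(G,S,y)$, for $y\in Y$, depends only on the isomorphism type of $(G,S)$.*

Sections 6 to 8 establish this lemma. The main result follows from it.

**Theorem 4.5.** *Coloured graphs of treewidth at most $k$ can be canonised in time $f(k)\cdot n$, for a computable function $f$.*

*Proof.* By Proposition 4.2, we may assume that $G$ is an atom. We canonise pairs $(G,S)$ where $S$ is an ordered clique, by downward induction on $|S|\le k+1$. The theorem is the case where $S$ is empty.

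If $S$ covers $G$, it provides the numbering. Otherwise, compute $Y$ by Lemma 4.4. For each $y\in Y$, let $Sy$ be the list $S$ followed by $y$.

- If $Sy$ is a clique, canonise $(G,Sy)$ recursively.
- Otherwise, no component $C$ of $G-Sy$ has a clique as its set of sources, since we would have $N[C]=V(G)$ and so $N(C)=Sy$. Attach the decompositions of Lemma 4.3 to a root bag $Sy$, record the order of $Sy$ in the colours, and apply Proposition 3.2.

In both cases, the numbered copy of $(G,S)$ depends only on the type of $(G,S,y)$. Keep the least of these copies, comparing their codes and then the numbers given to $S$. By Lemma 4.4, it depends only on the type of $(G,S)$. The recursion has bounded depth and bounded branching, and each call takes linear time. ∎

We take $\mathrm{can}(G)$ to be the resulting code.

## 5 Anchors

Let $G$ be an atom and let $C$ be a piece whose set $S$ of sources is not a clique. Put $\tau=3k+6$. The following definition and proposition are a variant of the construction in [20].

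**Definition 5.1.** The *anchor* $Z$ of $C$ is defined as follows.

1. If $|S|<\tau$, take for each ordered pair $(u,v)$ of non-adjacent sources the minimum $u$–$v$ separator of $G[C\cup\{u,v\}]$ closest to $u$. Then $Z$ is the union of these separators.
2. If $|S|\ge\tau$, take for each $L\subseteq S$ the leftmost minimum separation $(A_L,B_L)$ of $G[N[C]]$ with $L\subseteq A_L$ and $S\setminus L\subseteq B_L$. Then $Z$ is the union of the sets $A_L\cap B_L\cap C$.

**Proposition 5.2.** *The anchor is a non-empty subset of $C$, of size bounded in terms of $k$ and $|S|$. For every component $C'$ of $C\setminus Z$, the set $N(C')$ is not a clique, and $|N(C')|\le\max(|S|,\tau+k\tau^2)$.*

*Proof.* If $N(C')$ were a clique, then $N[C']=V(G)$ and so $S\subseteq N(C')$. This is impossible, since $S$ is not a clique.

In the first case, each separator is non-empty because $C$ is connected and adjacent to both $u$ and $v$. It has at most $k$ vertices because $G$ is saturated. We conclude using $N(C')\subseteq S\cup Z$.

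In the second case, each separation has order at most $|S|$, so $|Z|\le 2^{|S|}|S|$. The separation $(A,B)$ of $G[N[C]]$ given by (T2) has at least $k+2$ sources in each of $A$ and $B$. We can thus choose $L\subseteq S\cap A$ with $S\setminus L\subseteq B$ and $|L|,|S\setminus L|\ge k+2$. Then $(A_L,B_L)$ has order at most $k+1$, and so it separates two sources. A path between them through $C$ meets $Z$, so $Z$ is not empty.

It remains to show that $|N(C')|\le|S|$. We maintain a separation $(P,Q)$ of $G[N[C]]$ of order at most $|S|$, with $C'\subseteq P\setminus Q$ and $S\subseteq Q$. We start from $(N[C],S)$ and consider each $L$ in turn.

The connected set $C'$ avoids $A_L\cap B_L$. By symmetry, assume that it lies in $A_L\setminus B_L$. The separation $(P\cup A_L,Q\cap B_L)$ has $L$ on its left and $S\setminus L$ on its right, so its order is at least $|A_L,B_L|$. By (1), we may replace $(P,Q)$ by $(P\cap A_L,Q\cup B_L)$ without increasing the order.

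At the end, $Q$ contains $S\cup Z$. Hence $N(C')\subseteq P\cap Q$. ∎

*Proof of Lemma 4.3.* Give each piece $C$ the bag $N(C)\cup Z$, and give it the components of $C\setminus Z$ as children. By Proposition 5.2, this yields invariant decompositions of bounded width. They have at most $n$ nodes in total, because anchors are non-empty and pairwise disjoint.

Represent a piece by its sources and one of its vertices. These parameters are bounded. From them, MSO can define the anchor, the least vertex of each child, and the sources of the child containing a given vertex. By Proposition 3.1, a node costs constant time plus constant time per child. ∎

## 6 Closures

Let $H$ be a connected graph of treewidth at most $k$, and let $X$ be a non-empty set of vertices. We need an invariant version of (T3). Put $s=2k+2$.

**Definition 6.1.** Let $\mathcal D$ be the family of inclusion-maximal pieces among those which avoid $X$ and have at most $s$ sources. The *closure* $K$ of $X$ consists of the sources of the members of $\mathcal D$, and of the vertices which lie in no member of $\mathcal D$. The *skeleton* $\Gamma$ is the graph on $K$ in which two vertices are adjacent when $H$ has a path between them with no inner vertex in $K$.

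Observe that $X\subseteq K$, that $\Gamma$ is connected, and that both $K$ and $\Gamma$ are MSO-definable from $X$.

We use the bound on important separators [8, 21]: for non-adjacent vertices $v,t$ of any graph, at most $4^s$ sets are inclusion-maximal among the connected sets $D$ with $v\in D$, $t\notin N[D]$ and $|N(D)|\le s$. Adding a vertex $t$ adjacent to all of $X$ shows that every vertex of $H$ lies in at most $4^s$ members of $\mathcal D$. Important separators are used in a similar way in [15].

**Proposition 6.2.** *There are bounded constants $a,\kappa$ such that $|K|\le a|X|$, every component of $H-K$ has at most $a$ sources, and $\Gamma$ has treewidth at most $\kappa$.*

*Proof.* Take $K_0$ from (T3). Every vertex outside $K_0$ lies in a member of $\mathcal D$. By maximality, a member which avoids $K_0$ is a component of $H-K_0$, so its sources are in $K_0$. There are at most $4^s|K_0|$ other members. Thus $|K|\le(1+s4^s)|K_0|$.

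A component $C$ of $H-K$ meets some $D\in\mathcal D$, and it is contained in $D$ since $N(D)\subseteq K$. Each source of $C$ is either a source of $D$, or a vertex of $D$ which is a source of another member $D'$. Such a $D'$ is connected, meets $N[D]$ and is not contained in $D$. Hence it contains a source of $D$. There are at most $s4^s$ such members, so $|N(C)|\le s+s^24^s$.

Finally, contract each component of $H-K$, and take a decomposition of width at most $k$ of this minor. Replacing each contracted vertex by its neighbours in every bag gives a decomposition of $\Gamma$ of width less than $(k+1)a$. ∎

## 7 Rings

We now study skeletons of bounded degree. We write $B(v,r)$ for the ball of radius $r$ around $v$. The *$r$-type* of $v$ is the isomorphism type of the subgraph induced by this ball, rooted at $v$.

**Definition 7.1.** A *$w$-ring partition* of a graph is a partition of its vertices into connected *cells* $V_j$, for $j\in\mathbb Z_M$, with $M>2w$ and $1\le|V_j|\le w$, such that two distinct cells are joined by an edge exactly when they are consecutive.

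### 7.1 Finding a ring

**Proposition 7.2.** *From integers $\kappa,\Delta,d\ge2$, one can compute integers $R,w,m_0$ with the following property. Let $\Gamma$ be a connected graph with $m\ge m_0$ vertices, treewidth at most $\kappa$ and degree at most $\Delta$. Suppose that every $R$-type occurring in $\Gamma$ occurs at more than $m/d$ vertices. Then $\Gamma$ has a $w$-ring partition, which can be computed in time $O(m)$.*

*Proof.* Balls of radius $r$ have at most $\Delta^{r+1}$ vertices. Set

$$b=(\kappa+1)\Delta,\qquad r^*=b(d+1),\qquad \sigma=(\kappa+1)\Delta^{r^*+1},\qquad t=2\sigma+\kappa+1,$$

$$e=2t,\qquad \rho=10e,\qquad \Lambda=3\rho+3d,\qquad R=2\Lambda+d,\qquad w=\Delta^{\rho+1}.$$

Choose $m_0>3(w^2+w)$ large enough for $\Gamma$ to have a shortest path with more than $(b+1)(2\Lambda+1)$ vertices.

**Step 1: for all $u,v$, some vertex within distance $d$ of $v$ has the $2\Lambda$-type of $u$.**

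The number of $r$-types is non-decreasing in $r$, and it is less than $d$ for $r\le R$. So for some $r$ with $2\Lambda\le r<R$, it is the same at $r$ and $r+1$. The $r$-type of a vertex then determines its $(r+1)$-type, and hence the $r$-types of its neighbours.

Join two $r$-types when they occur at adjacent vertices. This graph is connected and has fewer than $d$ vertices. A shortest path in it from the type of $v$ to the type of $u$ lifts to a walk starting at $v$.

**Step 2: some piece $A$ has $|A|\le t$ and $|\partial A|\le b$, and contains a ball of radius $r^*$.**

Take a rooted binary decomposition of width at most $\kappa$. For each node, consider the set of vertices whose topmost bag is at or below it. At a lowest node where this set has more than $\sigma$ vertices, it has at most $t$.

This set has at most $\kappa+1$ neighbours, and so at most $b$ boundary edges. At most $\sigma$ vertices are within distance $r^*$ of these neighbours. Take the component of the set which contains one of its other vertices.

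**Step 3: every path $\gamma$ lies in a set $U$ with $|\partial U|\le b$ whose vertices are within distance $t$ of $\gamma$.**

For $0\le r\le r^*$, let $\lambda(r)$ be the least value of $|\partial A|$ over the pieces of size at most $t$ which contain a ball of radius $r$. This function is non-decreasing, with values in $[1,b]$. Hence $\lambda(r)=\lambda(r+d+1)$ for some $r$. Call this value $\lambda$.

A piece witnessing $\lambda(r+d+1)$ lies, with its sources, within distance $t$ of the centre of its ball. Step 1 thus gives a copy of it near every vertex $v$. This copy is a piece $A_v$ with

$$|A_v|\le t,\qquad|\partial A_v|=\lambda,\qquad B(v,r+1)\subseteq A_v .$$

We add the sets $A_v$ one at a time along $\gamma$, and show that their union $U$ always satisfies $|\partial U|\le\lambda$. When we add $A_v$ after the first step, $U\cap A_v$ contains $B(v,r)$. The component of $U\cap A_v$ containing this ball has size at most $t$, so $|\partial(U\cap A_v)|\ge\lambda$. Submodularity of the edge boundary gives

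$$|\partial(U\cup A_v)|\le|\partial U|+|\partial A_v|-|\partial(U\cap A_v)|\le\lambda .$$

**Step 4: for every $v$, there is a map $\xi\colon B(v,\Lambda-d)\to\mathbb Z$ with $\xi(v)=0$, which takes a value at least $2\rho$ and a value at most $-2\rho$, and which satisfies**

$$\big|\,|\xi(x)-\xi(y)|-\mathrm{dist}(x,y)\,\big|\le e\quad\text{for all }x,y.\tag{2}$$

Apply Step 3 to a shortest path $\gamma$ with more than $(b+1)(2\Lambda+1)$ vertices. Each of the at most $b$ vertices of $N(U)$ is within distance $\Lambda$ of at most $2\Lambda+1$ vertices of $\gamma$. So some vertex $u$ of $\gamma$ is at distance at least $\Lambda$ from both ends, and at distance more than $\Lambda$ from $N(U)$. Then $B(u,\Lambda)\subseteq U$.

Map each vertex of this ball to the position along $\gamma$, counted from $u$, of a nearest vertex of $\gamma$. This map satisfies (2), and it sends the vertices of $\gamma$ to their own positions.

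Distances within $B(u,\Lambda)$ are determined by the $2\Lambda$-type of $u$. By Step 1, we can transfer the map to a ball $B(v',\Lambda)$ with $\mathrm{dist}(v,v')\le d$. Restrict it to $B(v,\Lambda-d)$ and subtract its value at $v$, which is at most $d+e$ in absolute value. The copies of the vertices at positions $\pm(\Lambda-2d)$ give the two required values, since $\Lambda-3d-e\ge2\rho$.

**Step 5: the partition.**

Greedily choose a maximal set of *centres* at pairwise distances greater than $\rho$. By breadth-first search, assign every vertex to a nearest centre, so that the cells are connected. Cells have radius at most $\rho$, and so size at most $w$. All this takes time $O(m)$.

Fix a centre $p$ and its map $\xi$. Centres of adjacent cells are within distance $2\rho+1$ of $p$. By (2), distinct centres in the domain of $\xi$ have values more than $9e$ apart.

Suppose that a vertex $x$ in the cell of $p$ has a neighbour in the cell of another centre $q$. Then $\mathrm{dist}(x,p)$ and $\mathrm{dist}(x,q)$ differ by at most $2$. So $|\xi(x)|$ and $|\xi(x)-\xi(q)|$ differ by at most $2e+2<|\xi(q)|$, which forces

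$$|\xi(x)-\xi(q)/2|\le e+1.\tag{3}$$

At most one adjacent cell has a centre with a positive value. Indeed, suppose that $0<\xi(q')<\xi(q)$ for two such centres, and take $x$ as above for $q$. By (2) and (3),

$$\mathrm{dist}(x,q')<\xi(q)/2-7e+1<\xi(q)/2-2e-1\le\mathrm{dist}(x,p),$$

whereas $p$ is a nearest centre to $x$.

At least one adjacent cell has a centre with a positive value. Take $z$ with $\xi(z)\ge2\rho$. It is outside the cell of $p$, so a shortest path from $p$ to $z$ leaves this cell, say from the vertex $x$. By (2), $|\xi(x)|+|\xi(z)-\xi(x)|\le\xi(z)+3e$, so $\xi(x)\ge-3e/2$. By (3), the centre of the next cell cannot have a negative value.

The same holds on the negative side. Thus every cell is adjacent to exactly two others. As $\Gamma$ is connected, the cells form a cycle, of length at least $m/w>2w$. ∎

### 7.2 Heights

The partition depends on the choice of centres. We extract invariant coordinates from it by counting vertices. Put $c=w^2+w$.

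**Proposition 7.3.** *Given a graph $\Gamma$ with $m$ vertices and a $w$-ring partition, one can compute in time $O(m)$ two maps $h\colon V(\Gamma)\to\mathbb Z_m$, called heights, each with the following properties:*

1. *the values of adjacent vertices are at circular distance at most $c$;*
2. *each value is taken at most $w(w^2+1)$ times;*
3. *among any $c$ consecutive values, at least one is taken.*

*Up to exchanging them and adding a constant to each, the heights do not depend on the $w$-ring partition.*

*Proof.* Unroll the ring into an infinite graph $\tilde\Gamma$ with cells indexed by $\mathbb Z$. Let $\theta$ be its translation by $M$ cells.

For $v$ in cell $j$, the ball $B(v,w)$ of $\tilde\Gamma$ contains this cell and lies within cells $j-w$ to $j+w$. Let $F(v)$ be the component of $\tilde\Gamma-B(v,w)$ containing the cells of index less than $j-w$. It lies within the cells of index less than $j$.

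Choose integers $n_j$ such that $n_{j+1}-n_j$ is the size of cell $j$. Define $\tilde h(v)$ as $n_j$ minus the number of vertices which are in cells of index less than $j$ but not in $F(v)$. This is computable in constant time per vertex, and we have

$$n_j-w^2\le\tilde h(v)\le n_j,\qquad \tilde h(\theta v)=\tilde h(v)+m .$$

So $\tilde h$ induces a map to $\mathbb Z_m$. The three properties follow from these inequalities and from $1\le n_{j+1}-n_j\le w$. Reversing the order of the cells gives the second height.

Now observe that

$$\tilde h(u)-\tilde h(v)=|F(u)\setminus F(v)|-|F(v)\setminus F(u)|,$$

and that $F(v)$ is the component of $\tilde\Gamma-B(v,w)$ containing $\theta^{-i}v$ for all large $i$. Thus, up to a constant, $\tilde h$ is determined by the cover $\tilde\Gamma$ and by $\theta$. These are in turn determined by the winding numbers of closed walks around the ring. It remains to show that two $w$-ring partitions give the same winding numbers, up to a global sign.

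For the first partition, take a spanning tree of each cell and one edge between any two consecutive cells. This spanning subgraph has a unique cycle, which winds once. Every other edge closes a cycle of length at most $2w$ with it. Such a short cycle has winding number zero for both partitions, since both have more than $2w$ cells.

Closed walks can therefore be rerouted through the subgraph without changing either winding number. Hence the second winding number is a fixed integer multiple of the first. By symmetry, the factor is $\pm1$. ∎

## 8 Necklaces

A height cuts a graph into a circular sequence of slices. Consecutive slices can be glued in several ways, so we need a generalisation of circular words.

### 8.1 Selecting positions

**Definition 8.1.** A *necklace* of length $\ell$ consists of non-empty sets $P_i$ of bounded size, for $i\in\mathbb Z_\ell$, and of integer *names* $\nu_i(\pi,\pi')\in O(\ell)$, for all orderings $\pi$ of $P_i$ and $\pi'$ of $P_{i+1}$. We require that whenever $\nu_i(\pi,\pi')=\nu_j(\eta,\eta')$, the maps $\pi\mapsto\eta$ and $\pi'\mapsto\eta'$ are bijections which carry the whole table $\nu_i$ to $\nu_j$.

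A *matching* of length $r$ from $i$ to $j$ is a sequence of bijections $\varphi_u\colon P_{i+u}\to P_{j+u}$, for $0\le u\le r$, such that each pair $(\varphi_u,\varphi_{u+1})$ carries $\nu_{i+u}$ to $\nu_{j+u}$. It *ends* at $i+r$ and $j+r$. We write $i\sim j$ if there is a matching of length $\ell$ from $i$ to $j$ with $\varphi_0=\varphi_\ell$. This is an equivalence relation, and it is preserved by shifting both positions.

Let $p$ bound the sizes of the sets $P_i$. The proof of the next lemma adapts the stabiliser argument behind the local criterion for regular point systems [10].

**Lemma 8.2.** *If any two positions admit a matching of length $p!$, then every position is equivalent to one of $0,\dots,p!-1$.*

*Proof.* Let $\mathcal A_r(i)$ be the group of last components of the matchings of length $r$ from $i-r$ to itself. These groups decrease with $r$. For $r\le p!$, the hypothesis shows that their order does not depend on $i$. So for some $r<p!$, we have $\mathcal A_r(i)=\mathcal A_{r+1}(i)$ for all $i$.

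The group $\mathcal A_{u+1}(i+1)$ is determined by $\mathcal A_u(i)$ and $\nu_i$. By induction, $\mathcal A_u(i)=\mathcal A_r(i)$ for all $u\ge r$ and all $i$.

We show by induction on $u\ge r$ that there are matchings of length $u$ ending at any two positions. The case $u=r$ holds by hypothesis. Let $\varphi$ have length $u$ and end at $i,j$. Let $\psi$ have length $r+1$ and end at $i+1,j+1$. Then

$$\varphi_u^{-1}\psi_r\in\mathcal A_r(i)=\mathcal A_u(i).$$

Composing $\varphi$ with a suitable matching from $i-u$ to itself, we may assume that $\varphi_u=\psi_r$. Appending $\psi_{r+1}$ gives a matching of length $u+1$.

For each $i$, choose a matching of length $\ell$ from $0$ to $i$, with first component $\alpha_i$ and last component $\beta_i$. If $\alpha_i^{-1}\beta_i=\alpha_j^{-1}\beta_j$, then composing one matching with the inverse of the other shows that $i\sim j$. So there are at most $p!$ classes. Since $\sim$ is preserved by shifts, they are the residue classes modulo a divisor of $\ell$. ∎

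**Proposition 8.3.** *Given a necklace, one can compute in time $O(\ell)$ an invariant non-empty set $I$ of positions, and a bounded set $J\subseteq I$, such that every element of $I$ is equivalent to an element of $J$.*

Here invariance refers to rotations and to name-preserving bijections between necklaces.

*Proof.* A choice of orderings for consecutive sets $P_i,\dots,P_{i+r}$ spells a word of $r$ names. Two such stretches have the same lexicographically least word exactly when they admit a matching. The same holds when the first and last orderings are prescribed, for matchings which respect them.

The least word can be found in time $O(r)$. Scan the stretch backwards, keeping the relative order of the least suffixes that start from each ordering of the current set.

Compute the least word of length $p!$ at every position, and sort these words by radix sort. If they are all equal, return all positions as $I$ and the first $p!$ as $J$. This is correct by Lemma 8.2.

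Otherwise, keep the positions of the rarest word, breaking ties lexicographically. There are at most $\ell/2$ of them. They form a new necklace: the name between two consecutive kept positions, with given orderings, is the rank of the least word between them. These words have total length $O(\ell)$, so their ranks are computed in time $O(\ell)$.

Matchings of the new necklace extend to matchings of the old one. Thus positions which are equivalent in the new necklace are equivalent in the old one, and we may proceed recursively. The lengths decrease geometrically, so the total time is $O(\ell)$. ∎

### 8.2 Selecting candidates

*Proof of Lemma 4.4.* The graph $H=G-S$ is connected, because $G$ is an atom. Take $a,\kappa\ge2$ as in Proposition 6.2. Put $\Delta=4\kappa a$ and $d=2a$, and take $R,w,m_0$ from Proposition 7.2, with $m_0>a$.

Start from $X=V(H)$ and repeat the following steps.

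1. If $|X|<m_0$, return $Y=X$.
2. Compute the closure $K$ of $X$ and the skeleton $\Gamma$. Put $m=|K|$, so that $m_0\le m\le a|X|$.
3. If $\Gamma$ has vertices of degree greater than $\Delta$, replace $X$ by the set of these vertices and start again.
4. If some $R$-type occurs in $\Gamma$ at no more than $m/d$ vertices, take the first such type in a fixed order. Replace $X$ by the set of its occurrences and start again.
5. Otherwise, leave the loop.

The set $X$ is always non-empty and invariant. It is at least halved in Steps 3 and 4, since $\Gamma$ has at most $\kappa m$ edges. By Proposition 3.1, a round takes time $O(|X|+\sqrt n)$. Hence the loop takes time $O(n)$, and the answer in Step 1 is correct.

Assume that we reach Step 5. Propositions 7.2 and 7.3 provide two heights on $K$. We treat each height $h$ separately.

As $m>3c$, the values of a non-empty clique of $\Gamma$ lie in an arc $[i,i+c]$ for a unique value $i$ taken on this clique. We say that the clique *starts* at $i$. Put

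$$B_i=S\cup h^{-1}[i,i+c],\qquad P_i=h^{-1}[i,i+c-1].$$

These sets are bounded and non-empty, and $B_{i-1}\cap B_i=S\cup P_i$.

Let $C$ be a component of $H-K$. Its sources in $H$ form a non-empty clique of $\Gamma$. Its sources in $G$ form a bounded set. This set is not a clique, since otherwise $N[C]$ would contain $K$, whereas $m>a$. So Lemma 4.3 applies to $S\cup K$.

The $i$th *slice* is the coloured subgraph of $G$ induced by $B_i$ and by the components whose sources in $H$ start at $i$. We equip it with the decomposition obtained by attaching those of these components to the root bag $B_i$.

For all orderings $\pi$ of $P_i$ and $\pi'$ of $P_{i+1}$, make a copy of this slice in which the colours also record $S$, $\pi$ and $\pi'$. These copies have total size $O(n)$. Let $\nu_i(\pi,\pi')$ be their ranks, as computed by Proposition 3.2. This defines a necklace of length $m$. Compute $I$ and $J$ by Proposition 8.3.

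Suppose that $i\sim j$. For each $u\in\mathbb Z_m$, we get an isomorphism from slice $i+u$ to slice $j+u$. These isomorphisms fix $S$ pointwise, and consecutive ones agree on the set $P_{i+u}$ between them. Every vertex outside $S$ lies in an arc of consecutive slices, and every clique of $G$ lies in a slice. The isomorphisms therefore combine into an automorphism of $(G,S)$ which maps $P_i$ onto $P_j$.

It follows that the types of $(G,S,y)$ are the same whether $y$ ranges over $\bigcup_{j\in J}P_j$ or over $\bigcup_{i\in I}P_i$. We return the union $Y$ of the former sets over the two heights. The union of the latter sets over the two heights is invariant, by Propositions 3.2, 7.3 and 8.3. So $Y$ has the required property. ∎

This completes the proof of Theorem 4.5.

## 9 Conclusion and future work

Isomorphism and canonisation take linear time on every class of bounded treewidth. Colours on ordered cliques can encode interfaces and labelled hyperedges. So for each fixed width and finite alphabet, one can also decide in linear time whether two terms in the syntax of [12] denote the same graph.

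Our dependence on $k$ is very large, because we use tree automata and enumerate the types of large balls. In this respect the algorithms of [16, 20] remain better. Combining their dependence on $k$ with linear time is a natural next problem.

Another is to treat all classes excluding a minor. Rings would no longer be the only homogeneous graphs: toroidal grids already require a two-dimensional version of Sections 7 and 8.

## A Proofs for Section 3

*Proof of Proposition 3.1.* In linear time, encode the graph as a binary tree $T$ over a finite alphabet, so that vertices are nodes and adjacency is MSO-definable [2, 6]. The auxiliary order is the preorder of $T$. The formula is then evaluated by a deterministic bottom-up automaton with state set $Q$, which reads $T$ with marks for the variables.

After linear preprocessing of a forest, least common ancestors [17] and ancestors at a given depth [4] can be found in constant time.

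Assume first that $q=1$. Let $W$ consist of the root and the elements of the sets $X_i$, closed under least common ancestors. Building $W$ as a tree requires sorting these elements in preorder. This takes time $O(x+\sqrt n)$ by radix sort, or constant time if $x$ is bounded.

The remaining nodes form $O(|W|)$ *regions*. Each region is either a subtree, or a *context*: a subtree with one of its own subtrees removed.

Consider the forest on pairs (node, state), in which the parent of a pair describes one step of the automaton when the parent node and the sibling subtree carry no marks. Ancestor queries in this forest give the state transformation of any context in constant time.

Two passes over $W$ now compute the states with $y$ unplaced. They also compute, at each node of $W$ and at the top of each region, the set of states that would lead to acceptance. This determines which nodes of $W$ are solutions.

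We claim that the following can be done in constant time. Given a region, the state below it if it is a context, and a state $p$, find a node of the region whose marking by $y$ produces $p$ at its top, or report that there is none.

The claim suffices. When it returns a solution, add this node to $W$ with at most one common ancestor, and test that ancestor. This cuts the region into a bounded number of regions, whose data are computed in constant time. We search these in turn. The total time is $O(|W|+z)$.

For subtrees, answers to the claim are tabulated bottom-up. For contexts, consider a machine with $|Q|$ registers which walks up the spine of the context. Its *configuration* consists of the current state with $y$ unplaced, and of an injection into the registers from the set of states attainable by placing $y$ in the part already read. The register of a state holds a node witnessing it.

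At each step, an attainable state which arises from a previously attainable one inherits the register of the least such state. This is injective, since the automaton is deterministic. Every other attainable state takes a free register. The machine writes into it either the current node or a witness from the table of the sibling subtree.

There are boundedly many configurations, and a step depends only on the node and the configuration. The steps thus form a forest of linear size on pairs (node, configuration). An ancestor query gives the final configuration, and hence the register $j$ of $p$, if there is one.

It remains to find the last write to $j$ along the path. Precompute, for each pair, the first write to $j$ above it and the number of such writes up to the root. The difference of these numbers at the two ends of the path counts the writes on it. One ancestor query in the forest of writes to $j$ then finds the last one. This proves the claim.

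For $q>1$, use the previous case to list the at most $qz$ vertices occurring in some solution. Add them to $W$ and rebuild it. Label the resulting tree with the labels and marks of its nodes and with the effects of its regions on states. It has size $O(1+x+z)$ over a finite alphabet, and a fixed MSO formula defines the solutions in it by simulating the automaton. By [14], the solutions of a fixed MSO formula on a tree can be listed in time linear in the input and output sizes. ∎

*Proof of Proposition 3.2.* We process all decompositions together, by decreasing depth. For each node $t$ and each ordering $\pi$ of its adhesion set with its parent (empty at roots), we compute a rank $r(t,\pi)$. Two pairs of equal depth will have equal ranks exactly when the coloured decomposed graphs below them are isomorphic by a map respecting the orderings.

One initial bucket sort replaces the input colours by their ranks among the colours occurring in bags of the same depth.

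For a pair $(t,\pi)$, give each ordered clique $\chi$ of the torso a label with three parts:

- its colour in the graph, or $0$ if it is not a clique there;
- a bit telling whether $\chi=\pi$;
- the sorted list of the ranks $r(t',\chi)$, over the children $t'$ whose adhesion set is the set underlying $\chi$.

Isomorphisms of these labelled torsos are exactly the restrictions of isomorphisms of the graphs below. Indeed, the lists allow us to pair the children, whose isomorphisms then agree on the adhesion sets.

Sort the labels of the current depth and replace them by their ranks. Canonise each torso, using as colours the ranks of its labels among those it contains. Write down its code with the ranks from the whole depth, and sort these codes to obtain $r$.

Words can be sorted in time linear in their total length plus the size of the alphabet [1]. Here both are linear in the total size of the current depth and the next one. So the whole pass takes time $O(n)$. The ranks of the roots are the required ranks.

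To number a member, go down one depth at a time. At a pair $(t,\pi)$, number the new vertices in the canonical order of its labelled torso. List the adhesion set of each child $t'$ in this order, obtaining $\chi$, and continue with $(t',\chi)$. The children are ordered by $\chi$ and then by $r(t',\chi)$, using one radix sort per depth.

Tied children are isomorphic over their common adhesion set. The resulting code therefore depends only on the ranks and on the codes of the torsos, which are invariant. ∎

## B Proof for Section 4

*Proof of Proposition 4.2.* We first saturate the graph. Add an edge between any two non-adjacent vertices which cannot be separated by at most $k$ other vertices.

In a decomposition of width at most $k$ whose adjacent bags are distinct, two vertices sharing no bag are separated by an adhesion set, of size at most $k$. So the treewidth remains at most $k$. No new edge crosses a separator of size at most $k$, so the new graph is saturated.

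The $O(n)$ new edges are listed by Proposition 3.1. We increase all colours by one, and give colour $1$ to the new ordered cliques. This preserves and reflects isomorphisms.

We now show, by downward induction on $j\le k+2$, that coloured saturated graphs with no clique separator of size less than $j$ can be canonised in linear time. For $j=k+2$ these graphs are atoms, and the case $j=0$ is our goal.

Let $G$ be such a graph, and let $\mathcal S$ be its set of clique separators of size $j$. Assume that $\mathcal S$ is not empty. A *block* is a maximal set in which no two vertices are separated by a member of $\mathcal S$. We claim that:

- the incidence graph between blocks and members of $\mathcal S$ is a tree decomposition of $G$;
- each block has more than $j$ vertices and has no clique separator of size at most $j$.

Take $S\in\mathcal S$. Every component $C$ of $G-S$ has $N(C)=S$, since there is no smaller clique separator. Paths leaving $G[N[C]]$ can be shortcut through $S$. Hence the clique separators of size at most $j$ of this subgraph are exactly the members of $\mathcal S\setminus\{S\}$ that it contains, and they separate the same pairs of its vertices as in $G$. The other members of $\mathcal S$ separate none of its vertices.

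The blocks of $G$ are thus those of the graphs $G[N[C]]$. By induction on $|\mathcal S|$, the claim holds for each of these graphs, or the graph is a single block. The clique $S$ lies in exactly one block of each, since it is not a separator there. Joining these blocks to $S$ proves the claim.

The decomposition has total size $O(n)$. Two blocks share at most $j$ vertices, so a block is identified by its $j+1$ least vertices. Blocks, their elements and their incidences with $\mathcal S$ are MSO-definable, so Proposition 3.1 computes the decomposition in linear time.

All leaves of this bipartite tree are blocks. It therefore has a unique centre, which we take as its root. The rooted decomposition is invariant. Its torsos are induced subgraphs of $G$, hence saturated, and they have no clique separator of size at most $j$. We conclude by the induction hypothesis and Proposition 3.2. ∎
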